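# Stable blow up for 1-equivariant energy critical Schrödinger maps into a Kähler threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study 1-equivariant Schrödinger maps from the plane into $\mathbb S^2\times\mathbb S^2\times\mathbb T^2$. For suitable Kähler metrics, arbitrarily $C^1$ close to the product metric, we prove that an $H^1$ open set of smooth data leads to finite time blow up, by concentration of a bubble of energy. The rotation parameter of the bubble is left free. The proof rests on a Morawetz functional and uses no approximate solution.

## 1. Introduction

### 1.1. Setting of the problem

Let $(\mathcal N,g,J)$ be a compact Kähler manifold, and let $\tau(u)$ be the tension field of a map $u$. The Schrödinger map problem on the plane is

$$\partial_tu=J\tau(u),\qquad u|_{t=0}=u_0,\qquad u(t):\mathbb R^2\to\mathcal N.\tag{1.1}$$

It conserves the energy $E(u)=\frac12\int|\nabla u|^2dx$, which is invariant under the scaling $u\mapsto u(t/\lambda^2,x/\lambda)$.

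We use the local theory of [DW], [Mc] in the following form. Embed $\mathcal N$ in a Euclidean space, and let $u_0-u_\infty\in H^\infty=\bigcap_kH^k$ for a point $u_\infty\in\mathcal N$. Then (1.1) has a unique maximal solution with $u-u_\infty\in C([0,T);H^\infty)$. If $T<\infty$, then $\|\nabla u(t)\|_{H^2}$ is unbounded, and we say that $u$ blows up.

### 1.2. On the stability of singularities

For the target $\mathbb S^2$, Merle, Raphaël and Rodnianski [MRR] constructed 1-equivariant solutions which blow up. Other regimes were obtained in [Pe] and [JXYZ]. In higher equivariance classes, solutions near the ground state are global [GNT], [BPT]; see [Y] for infinite time bubble towers.

The data of [MRR] form a set of codimension one. The scale of the bubble is coupled to its phase, and a generic phase velocity stops the collapse. The formal and numerical study [BW] points to the same conclusion. The stable regimes of [RR] and [RS], for wave maps and the heat flow, are set in the corotational class, where the phase is frozen.

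This leaves a basic question:

*Does the energy critical Schrödinger map flow have a stable singular dynamics?*

To our knowledge, no open set of blow up data was known for (1.1), for any target.

### 1.3. Statement of the result

Let $\mathcal N=\mathbb S^2\times\mathbb S^2\times\mathbb T^2$, with points $(v,\tilde v,f)$, where $f=f_1+if_2$ is taken modulo $2\pi(\mathbb Z+i\mathbb Z)$. Let $g_*$ be the product of the flat metric with one half of the round metric on each sphere. Let $\mathcal R_\theta$ rotate both spheres by the angle $\theta$ about $e_3$. A map is *1-equivariant* if $u(e^{i\theta}x)=\mathcal R_\theta u(x)$.

**Theorem 1.1 (Stable blow up).** *Let $\epsilon>0$. There are an $\mathcal R_\theta$ invariant Kähler metric $g$ in the Kähler class of $g_*$, with $\|g-g_*\|_{C^1}<\epsilon$, and constants $\rho_*,C>0$, such that the following holds for all small $\delta_*>0$.*

*Let $u_\infty=(e_3,-e_3,f^\infty)$ with $f_1^\infty\notin2\pi\mathbb Z$. Let $u_0=(v,\tilde v,f)$ be 1-equivariant, with $u_0-u_\infty\in H^\infty$ and*

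$$v(0)=-e_3,\qquad\sup|v+\tilde v|<\rho_*,\qquad E(u_0)<4\pi+\delta_*(1-\cos f_1^\infty)^2.\tag{1.2}$$

*(i) The solution blows up at a finite positive time $T$, and also at a finite negative time.*

*(ii) The singularity is a concentrating bubble. There is $\lambda(t)>0$ with $\lambda(t)^2\le C(T-t)$ and*

$$\sup_x\Big|v_3(t,x)-\frac{|x|^2-\lambda(t)^2}{|x|^2+\lambda(t)^2}\Big|\le C\sqrt{\delta_*}.$$

*For every $R>0$, the energy in $\{|x|<R\}$ is at least $4\pi-C\sqrt{\delta_*}$ for $t$ near $T$.*

*(iii) The set of such data is nonempty. It is open for the $H^1$ topology among 1-equivariant maps in $u_\infty+H^\infty$.*

*Comments on the result*

*1. Stability.* The symmetry is the one used in [MRR], and no parameter is tuned. Every datum satisfying (1.2) blows up, whatever its phase velocity. So the instability by rotation is not a general feature of Schrödinger maps.

*2. The mechanism.* The bubble is tied to its value at infinity by a long neck in the torus factor, and the neck squeezes it. For the heat flow this idea is due to Topping [To], who combined warped products of $\mathbb T^2$ and $\mathbb S^2$ with the no neck property [QT]. That argument needs dissipation, which (1.1) lacks. Our main step, Proposition 4.1, supplies a substitute.

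*3. Related methods.* Blow up is obtained by contradiction, as in [Gl], from a local virial estimate, as in [MR]. Writing the virial in a factorized variable which vanishes on solitons is in the spirit of [KMM]. The factorization is that of [Bo].

*4. What is not proved.* The target is not the round sphere, where blow up is expected to be nongeneric. We do not treat non equivariant perturbations, and we do not determine the blow up speed.

**Notations.** We set $s=\log r$ and $\eta=\frac14$. A prime denotes the covariant derivative in $s$. Before Section 6, integrals and norms are taken with respect to $ds$, and $\|\cdot\|_I$ is the $L^2(I)$ norm. We fix a smooth nonincreasing $\chi_0$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

Parameters are chosen in the order $\nu,\Lambda,L,\rho,(\rho_*,\mu),N,\delta_*$. In Sections 2–4, implicit constants may depend on $\nu,\Lambda,L,\rho$, and dependence on $N$ is displayed.

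### 1.4. Strategy of the proof

**step 1** A Lagrangian bubble. The antidiagonal $\{\tilde v=-v\}$ is a Lagrangian harmonic sphere. We stiffen the metric around it, so that it becomes stable. The flow then becomes a Hamiltonian system whose *positions* include both the scale and the phase of the bubble.

**step 2** The neck. We make the area of this sphere depend on $f_1$, with a minimum at $f_1=0$. The energy pins $f_1$ near $2\pi\mathbb Z$ on the bubble, while $f_1\to f_1^\infty$ at infinity. The bubble carries a charge $a$, and in a static picture $f_1\approx a\log(r/\lambda)$.

**step 3** The Lyapunov functional. Because the bubble is Lagrangian, we can pair the momenta with quantities that vanish on all bubbles and all static necks. The derivative of this pairing controls the radiation, up to an error $\lambda^{-\eta}a^4$. A further functional measures the force $a^2/2$ of the neck on the bubble and absorbs this error.

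**step 4** Conclusion. The total functional is small. Its derivative is bounded below as long as the neck exists. Hence the solution cannot be global.

Section 2 constructs the metric, and Section 3 describes the regime enforced by the energy. Section 4 contains the monotonicity formula. Sections 5 and 6 prove the theorem.

## 2. The 1-equivariant flow in Darboux coordinates

### 2.1. The product metric

For $\phi$ in the unit sphere, let $V=e_3-\phi_3\phi$ and $K=e_3\times\phi$. These fields are orthogonal, and

$$|V|^2=|K|^2=1-\phi_3^2,\qquad\nabla V=-\phi_3\,\mathrm{Id},\qquad|\nabla_\xi K|=|\phi_3||\xi|.\tag{2.1}$$

The nonconstant solutions of $\phi'=V(\phi)$ are harmonic maps, with $\phi_3=\tanh(s-\log\lambda)$.

Away from $\{v=\tilde v\}$, set

$$\phi=\frac{v-\tilde v}{|v-\tilde v|},\qquad\xi=\pm\frac12(v+\tilde v)\times\phi\in T_\phi\mathbb S^2 .$$

For the right sign, the Kähler form is

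$$\omega=-d(\xi\cdot d\phi+f_2\,df_1).\tag{2.2}$$

Indeed, the map to $T\mathbb S^2$ is $SO(3)$ equivariant and intertwines the moment maps. The difference of the two forms therefore vanishes on the orbit directions. These generically have codimension one, so the difference is zero.

The antiholomorphic isometry $\iota(v,\tilde v,f)=(-\tilde v,-v,\bar f)$ acts by $(\xi,f_2)\mapsto(-\xi,-f_2)$. By *the symmetries* we mean $\iota$, the rotations $\mathcal R_\theta$, and the translations in $f_2$.

Up to terms of order at least three in $(\xi,D\xi)$,

$$g_*=|d\phi|^2+|D\xi|^2+A(\xi)(d\phi,d\phi)+|df|^2,\qquad\operatorname{tr}A(\xi)=\Lambda_0|\xi|^2,\tag{2.3}$$

where $A$ is quadratic in $\xi$ and $\Lambda_0$ is an absolute constant. Terms of odd order are excluded by $\iota$. Terms $\xi\,D\xi\,d\phi$ are excluded by the half turn about $\phi$.

### 2.2. Construction of the metric

Define $\chi_L$ by $\chi_L(\tanh\sigma)=\chi_0(-\sigma-L)$. Fix a smooth $\chi\ge0$, not identically zero, supported in $[\tanh3,\tanh4]$. Both are evaluated at $\phi_3$. Put

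$$W=1-\cos f_1,\qquad U=\phi_3^2+(\Lambda_0+\Lambda\chi_L)(1-\phi_3^2).$$

For $\Lambda$ and $L$ large we have $U\ge\frac12$. For an equivariant map, write

$$\psi=\phi'-V(\phi),\qquad p=f_2',\qquad z=(\psi,\xi,\xi',p).$$

**Proposition 2.1 (The target).** *Given $\Lambda$ and $L$, take $\rho$ and then $\mu$ small. There is a Kähler metric $g$ in the class of $g_*$, invariant under the symmetries, with $\|g-g_*\|_{C^1}<\epsilon$. It equals $g_*$ where $\phi_3<\tanh(-L-1)$.*

*Near $\{\tilde v=-v\}$ there are coordinates $(\phi,\xi,f)$, agreeing with the previous ones on that set, in which the symmetries act as before and (2.2) holds. In them $E=2\pi\mathcal E$, $\mathcal E=\int\mathfrak e$, where*

$$\mathfrak e=V\cdot\phi'+\tfrac12\big(|\psi|^2+|\xi'|^2+U|\xi|^2\big)+R_1+\tfrac12\big(p^2+f_1'^2\big)+\mu W\chi\,V\cdot\phi'+\mu R_2 .\tag{2.4}$$

*The remainders are polynomials of degree at most two in $(\psi,\xi',p,f_1')$. Their coefficients are smooth in $(\phi,\xi,f_1)$, uniformly in $\mu$. Moreover:*

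- *$R_1$ depends only on $(\phi,\xi,\psi,\xi')$ and vanishes to third order at $z=0$;*
- *$R_2$ is supported in $\{\phi_3\in\operatorname{supp}\chi\}$ and vanishes to second order at $z=0$.*

Counting degrees, we get

$$|R_1|\lesssim|\xi||z|^2,\qquad|R_2|\lesssim|z|^2+|\xi||z||f_1'|+|\xi|^2f_1'^2 .\tag{2.5}$$

The same bounds hold for derivatives in $(\phi,f_1)$.

**Proof.** For a real function $\Phi$, let $\mathcal L\Phi(X,X)=\frac14\big(D^2\Phi(X,X)+D^2\Phi(JX,JX)\big)$ in holomorphic coordinates. Adding $\mathcal L\Phi$ to a Kähler metric adds $d(-\frac14d\Phi\circ J)$ to its Kähler form.

**step 1** Stiffness. Let $\Phi_1=\frac\Lambda4\chi_L|\xi|^4\chi_0(|\xi|/\rho-1)$ and $g_1=g_*+\mathcal L\Phi_1$. Then $\|g_1-g_*\|_{C^1}\to0$ as $\rho\to0$.

Moser's argument [Mo], with the above primitive, gives a diffeomorphism which restores (2.2). It commutes with the symmetries, is the identity off $\operatorname{supp}\Phi_1$, and equals $\mathrm{id}+O(|\xi|^3)$. So, to the order shown in (2.3), the only change is the addition of

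$$\tfrac\Lambda4\chi_L\big(|\xi|^2|d\phi|^2+2(\xi\cdot d\phi)^2\big).$$

The energy density is $\frac12\big(g_1(u',u')+g_1(\partial_\theta u,\partial_\theta u)\big)$. Insert $\phi'=V+\psi$, and use (2.1) together with $\frac12(|\phi'|^2+|V|^2)=V\cdot\phi'+\frac12|\psi|^2$. This gives (2.4) with $\mu=0$.

**step 2** Coupling. In the new coordinates, let $\Phi_2=2\mu W\chi|\xi|^2\chi_0(|\xi|/\rho-1)$ and $g=g_1+\mathcal L\Phi_2$. The restriction of $\mathcal L\Phi_2$ to $\{\xi=0\}$ is $\mu W\chi|d\phi|^2$.

Apply Moser's argument again. The diffeomorphism commutes with the symmetries, fixes $\{\xi=0\}$ pointwise, is the identity off $\operatorname{supp}\Phi_2$, and is $O(\mu)$ close to the identity in every $C^k$.

The energy density therefore changes by $\mu$ times a function supported in $\{\phi_3\in\operatorname{supp}\chi\}$. By $\iota$ invariance, this function is even in $(\xi,\xi',p)$. At $(\xi,\xi',p)=0$ it equals $W\chi(V\cdot\phi'+\frac12|\psi|^2)$. This proves (2.4). ∎

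### 2.3. Hamiltonian formulation

By (2.2), equivariant solutions obey Hamilton's equations for $\mathcal E$ with respect to the measure $r^2ds$. The positions are $(\phi,f_1)$ and the momenta are $(\xi,f_2)$. To a functional $\mathcal F$ we associate the field

$$(Y_\phi,Y_{f_1})=-r^{-2}\frac{\delta\mathcal F}{\delta(\xi,f_2)},\qquad(Y_\xi,Y_{f_2})=r^{-2}\frac{\delta\mathcal F}{\delta(\phi,f_1)},$$

where variations of $\xi$ are covariant. Then

$$\frac d{dt}\mathcal F=d\mathcal E[Y]+\partial_t\mathcal F,\tag{2.6}$$

where the last term accounts for time dependent parameters. All fields used below are $O(r)$ at the origin, and are compactly supported or $O(r^{-4})$ at infinity. So no boundary terms arise.

We write $\partial_Y$ for the variation along $Y$. With $\mathrm{Rm}$ denoting the curvature tensor,

$$\partial_Y\psi=Y_\phi'+\phi_3Y_\phi,\qquad\partial_Y\xi'=Y_\xi'+\mathrm{Rm}(Y_\phi,\phi')\xi .\tag{2.7}$$

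Since $V\cdot\phi'=\phi_3'$, maps going from $\phi=-e_3$ to $\phi=e_3$ satisfy

$$\mathcal E=2+\mathcal E_b+\mathcal E_f+\mu\int R_2,$$

where

$$\mathcal E_b=\int\tfrac12\big(|\psi|^2+|\xi'|^2+U|\xi|^2\big)+R_1,\qquad\mathcal E_f=\int\tfrac12(p^2+f_1'^2)+\mu W\chi V\cdot\phi'.$$

The density $\chi V\cdot\phi'$ is an exact derivative. Hence, for a variation of $\phi$ alone,

$$d\mathcal E_f[Y]=-\mu\int\sin f_1\;f_1'\,\chi\,V\cdot Y_\phi .\tag{2.8}$$

## 3. The trapped regime

Fix $u_0$ as in Theorem 1.1. Set $d=\operatorname{dist}(f_1^\infty,2\pi\mathbb Z)$ and $\delta=\sqrt{\delta_*}\,d^2$, so that $\mathcal E\le2+\delta^2$.

### 3.1. Coercivity and modulation

Given $\lambda$, we write

$$\sigma=s-\log\lambda,\qquad\kappa=\tanh\sigma,\qquad h=\operatorname{sech}\sigma,$$

$$I_1=\{\tfrac12\le\sigma\le1\},\qquad I_2=\{2\le\sigma\le5\}.$$

Fix a smooth $\varpi\ge0$ supported in $[\frac12,1]$, with integral one.

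**Lemma 3.1 (Trapping).** *Throughout the lifespan of $u$,*

$$\int|z|^2+f_1'^2+\mu W\chi|V|^2\lesssim\delta^2,\qquad\|\xi\|_\infty\lesssim\delta .\tag{3.1}$$

*There is a unique $\lambda(t)$ with $\int\varpi(\sigma)(\phi_3-\kappa)=0$. It is smooth in $t$, and*

$$|\phi_3-\kappa|\lesssim\delta,\qquad|V|\lesssim h+\delta .\tag{3.2}$$

**Proof.** Use (2.5), $U\ge\frac12$, and $V\cdot\phi'\ge\frac12|V|^2-\frac12|\psi|^2$. If $\rho_*$ and $\mu$ are small and $\|\xi\|_\infty\le2\rho_*$, the integral in (3.1) is $\lesssim\mathcal E-2$. This integral also controls $\|\xi\|_\infty^2$. A continuity argument proves (3.1), and shows that the values of $\phi$ at $r=0$ and $r=\infty$ are preserved.

Let $\phi_3=-\cos\vartheta$ with $\vartheta\in[0,\pi]$. Then $|\vartheta'-\sin\vartheta|\le|\psi|$ almost everywhere. Start from a point $s_0$ where $\vartheta=\pi/2$. The equilibrium $\pi$ is exponentially attracting for increasing $s$, and $0$ is exponentially attracting for decreasing $s$. Gronwall's lemma gives $|\vartheta-2\arctan e^{s-s_0}|\lesssim\|\psi\|_2$.

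Every solution $\log\lambda$ of the defining equation is therefore within $O(\delta)$ of $s_0$. There $\int\varpi(\sigma)\phi_3'\gtrsim1$, which gives existence, uniqueness and smoothness. ∎

In particular, $\chi(\phi_3)$ and $R_2$ are supported in $I_2$.

In the coordinate $\zeta=(\phi_1+i\phi_2)/(1-\phi_3)$, the vector $\psi$ is represented by $\zeta'-\zeta=r(\zeta/r)'$. Put $b=\int\varpi(\sigma)\,\zeta/r$. For $\sigma\le1$, let $\varepsilon\in T_\phi\mathbb S^2$ be represented by $\zeta-br$. Integrating $(\zeta/r)'$ gives

$$\|\varepsilon\|_{L^2\cap L^\infty(\sigma\le1)}\lesssim\|\psi\|_{\{\sigma\le1\}},\qquad\|\varepsilon\|_{L^\infty(I_1)}\le C\|\psi\|_{I_1}.\tag{3.3}$$

Here, and in (3.8) below, $C$ is absolute.

For fixed $b$ and $r$, regard $\varepsilon$ as a vector field on the sphere. It satisfies $\nabla\varepsilon=\mathrm{Id}+O(|\varepsilon|)$ and $\partial_s\varepsilon+[V,\varepsilon]=0$. Along the solution this gives

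$$\varepsilon'+\phi_3\varepsilon=\nabla_\psi\varepsilon=\psi+O(\delta|\psi|).\tag{3.4}$$

### 3.2. The charge of the neck

Define

$$\varrho=\mu\sin f_1\;\chi|V|^2,\qquad q=\int_{-\infty}^s\varrho,\qquad a=q(+\infty),\qquad w=f_1'-q .$$

Thus $w$ is the deviation of the slope of $f_1$ from its static value.

Let $\bar a=\mu\sup_{I_2}|\sin f_1|$, so that $|\varrho|+|q|\lesssim\bar a$. We have $\int\chi|V|^2\gtrsim1$. The oscillation of $f_1$ on $I_2$ is $\lesssim\|f_1'\|_{I_2}\lesssim\|w\|_{I_2}+\bar a$. For $\mu$ small, these facts and (3.1) give

$$\bar a\lesssim|a|+\|w\|_{I_2},\qquad\bar a+\|w\|_{I_2}\lesssim\delta .\tag{3.5}$$

**Lemma 3.2 (Modulation equations).** *Let $Y$ have only momentum components, and be supported in an interval $I$ of length between $\frac12$ and $3$. Then*

$$|d\mathcal E[Y]|\lesssim\|z\|_I\,\|Y\|_{H^1(I)} .\tag{3.6}$$

*Moreover,*

$$|\lambda\lambda_t|\lesssim\|z\|_{I_1},\qquad\lambda^2|a_t|\lesssim\|z\|_{I_2},\tag{3.7}$$

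$$\lambda^3|b_t|\le C\big(\|\xi'\|_{I_1}+\Lambda\|\xi\|_{I_1}\big)+O(\delta\|z\|_{I_1}).\tag{3.8}$$

**Proof.** For (3.6), differentiate (2.4) in $(\xi,\xi',p)$. Then use $H^1(I)\subset L^\infty(I)$ and (3.1).

A functional $\int G(s,\phi,f_1)$ has a field with only momentum components, namely $r^{-2}\nabla_{(\phi,f_1)}G$. Applying (2.6) and (3.6) to $G=\varpi\phi_3$ and to $G=\varrho$ gives (3.7).

For $G=\varpi\zeta/r$, the term $\int\xi'\cdot Y_\xi'+U\xi\cdot Y_\xi$ gives the main part of (3.8). The remainder $R_1$ contributes to the error. So does the term $\frac{\lambda_t}\lambda\int\varpi\,(\zeta/r)'$, which comes from the motion of $\varpi$. ∎

## 4. The Lyapunov functional

In this section we assume $\lambda\le e^{-N-1}$, with $N\ge5$.

### 4.1. Definition and statement

Introduce the weights

$$\bar m=\lambda^{-\eta}\big(e^{-\eta\sigma}\chi_0(2-4\sigma)+\nu\chi_0(2\sigma-1)\big),\qquad m=\bar m\,\chi_0(s),$$

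$$n=\tfrac54\nu\lambda^{-\eta}\chi_0(2\sigma-1).$$

For $\sigma\ge1$ we have $\bar m=r^{-\eta}$ and $n=0$. For $\sigma\le\frac14$ we have $\bar m=\nu\lambda^{-\eta}$.

Define $H$ and $B$, by convolution with the integrable Green's functions, as the solutions of

$$H''+H'-6H=w'=f_1''-\varrho,\qquad(\partial_s+4)(\partial_s-1)B=r^{-\eta}\chi_0(s)p .\tag{4.1}$$

Then $\|H\|_{H^1}\lesssim\delta$ and $\|r^{\eta/2}B\|_{H^2}\lesssim\|r^{-\eta/2}\chi_0p\|_2$. Integrating the first equation gives

$$w=H'+H-6G,\qquad G=\int_{-\infty}^sH .\tag{4.2}$$

With $\chi_N=\chi_0(|\sigma|-N)$, set

$$\mathcal F_1=-\int r^2\,\xi\cdot(m\psi+n\varepsilon),\qquad\mathcal F_2=\int r^{2-\eta}\chi_0(s)\,pH,$$

$$\mathcal F_3=a^2\lambda^{-\eta}\mathcal P,\qquad\mathcal P=\int r^2\chi_N\,\xi\cdot V .$$

The role of dissipation is played by $\mathcal D=\mathcal D_b+\mathcal D_f$, where

$$\mathcal D_b=\int_{s\le0}\bar m\big(|\psi|^2+|\xi|^2+|\xi'|^2\big),\qquad\mathcal D_f=\int_{s\le0}r^{-\eta}\big(p^2+w^2+H^2+H'^2\big).$$

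These integrals are finite because $u$ is smooth at the origin.

**Proposition 4.1 (Monotonicity).** *The parameters can be chosen so that the following holds for some $c,C_1>0$ and all small $\delta$. The functional $\mathcal F=\mathcal F_1+\mathcal F_2+8C_1\mathcal F_3$ satisfies*

$$|\mathcal F|\le C_N\delta^2,\qquad\frac{d\mathcal F}{dt}\ge c\big(\mathcal D+\lambda^{-\eta}a^4\big)-C_N\delta^2 .\tag{4.3}$$

### 4.2. Proof of Proposition 4.1

The bound on $|\mathcal F|$ follows from (3.1), (3.3) and (3.5). We turn to the derivative.

**step 1** The bubble.

The field $Y^1$ of $\mathcal F_1$ has components

$$Y^1_\phi=m\psi+n\varepsilon,\qquad Y^1_\xi=m\xi'+\big(m'+(2-\phi_3)m\big)\xi-n(\nabla\varepsilon)^*\xi .$$

Let $\ell=m'+(2-\kappa)m-n$. By (2.7), (3.2) and (3.4),

$$\begin{aligned}
\partial_{Y^1}\psi&=m\psi'+(m'+\kappa m+n)\psi+n'\varepsilon+O(\delta\bar m|z|),\\
\partial_{Y^1}\xi&=m\xi'+\ell\xi+O(\delta\bar m|\xi|),\\
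\partial_{Y^1}\xi'&=(m\xi'+\ell\xi)'+O(\delta\bar m|z|).
\end{aligned}\tag{4.4}$$

In the last line we used $\mathrm{Rm}(\psi,\phi')=\mathrm{Rm}(\psi,V)$ and $|\psi||\xi|\lesssim\delta|z|$.

We first treat $R_1$. Each of its arguments varies by $m$ times its $s$ derivative, plus a remainder. The remainder is $O(\bar m)$ for $\phi$, it is $O(\bar m|\xi|)$ for $\xi$, and it is $O(\bar m(|z|+|\varepsilon|\mathbf 1_{I_1}))$ for $\psi$ and $\xi'$. Therefore

$$\partial_{Y^1}R_1=m\,(R_1)'+O\big(\bar m|\xi|(|z|^2+|\varepsilon|^2\mathbf 1_{I_1})\big).$$

Integrating the first term by parts removes all second derivatives. The total is $O(\delta\mathcal D+\delta^2)$.

In the quadratic part of $\mathcal E_b$, we replace $U(\phi_3)$ by $U(\kappa)$ and integrate by parts. The variation of $U$ is cubic in the small quantities. The zone $0\le s\le1$ contributes $O(\delta^2)$. Using $(h^2)'=-2\kappa h^2$, we obtain

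$$\begin{aligned}
d\mathcal E_b[Y^1]=\int_{s\le0}\Big[&c_1|\psi|^2+n'\varepsilon\cdot\psi+c_2|\xi'|^2\\
&+\big(\Lambda h^2c_3+c_4+O_\nu(\Lambda e^{-2L}\bar m)\big)|\xi|^2\Big]+O(\delta\mathcal D+\delta^2).
\end{aligned}\tag{4.5}$$

Here, with $U_0=\kappa^2+\Lambda_0h^2$,

$$c_1=\tfrac12m'+\kappa m+n,\qquad c_2=\tfrac32m'+(2-\kappa)m-n,$$

$$c_3=\tfrac12m'+2m-n,\qquad c_4=\ell U_0-\tfrac12\ell''-\tfrac12(mU_0)'.$$

The term $O_\nu(\Lambda e^{-2L}\bar m)$ comes from $1-\chi_L$, and its constant depends only on $\nu$.

The first summand of $\bar m$ contributes nonnegatively to $c_1,c_2,c_3$, because $\kappa>\eta/2$ on its support. Also $\tanh\frac12<\frac12$. Hence, with an absolute $C$,

$$\lambda^\eta(c_1,c_2,c_3)\ge\nu\big(\tfrac14,\tfrac14,\tfrac34\big)\qquad\text{for }\sigma\le\tfrac12,$$

$$\lambda^\eta c_j\ge\tfrac13e^{-\eta\sigma}-C\nu\mathbf 1_{I_1}\qquad\text{for }\sigma\ge\tfrac12,\quad j=1,2,3.\tag{4.6}$$

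The function $c_4/\bar m$ depends only on $\sigma$ and $\nu$. Its limits are positive: it tends to $\frac74$ at $-\infty$ and to $\frac34\cdot\frac{31}{32}+\frac18$ at $+\infty$.

By (3.3), $\int|n'\varepsilon\cdot\psi|\le C\nu\lambda^{-\eta}\|\psi\|_{I_1}^2$.

It remains to bound $\partial_t\mathcal F_1$. The weights depend on $\lambda$ only where $\sigma\le1$, so this dependence contributes $O(|\lambda\lambda_t|\mathcal D)=O(\delta\mathcal D)$. By (3.8), and up to another $O(\delta\mathcal D)$, the dependence on $b$ contributes at most

$$\begin{aligned}
&C\nu\lambda^{-\eta}\big(\|\xi'\|_{I_1}+\Lambda\|\xi\|_{I_1}\big)\int_{\sigma\le1}e^{3\sigma}|\xi|\\
&\qquad\le\lambda^{-\eta}\Big(\frac{\nu\Lambda}4\|h\xi\|^2_{\{\sigma\le1\}}+C\nu\big(\|\xi'\|_{I_1}^2+\Lambda\|\xi\|_{I_1}^2\big)\Big).
\end{aligned}$$

Choose $\nu$ small, independently of $\Lambda$. Then (4.6) absorbs this quantity and the $n'$ term, and leaves a fixed fraction of $c_1,c_2,c_3$. Next choose $\Lambda$ so large that the remaining part of $\Lambda h^2c_3$, added to $c_4$, is bounded below by a positive multiple of $\bar m$. Finally choose $L$ large. We conclude that

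$$d\mathcal E_b[Y^1]+\partial_t\mathcal F_1\ge c\,\mathcal D_b-C\delta\mathcal D-C\delta^2 .\tag{4.7}$$

The quadratic form did not involve $\rho$, so $\rho$ may now be fixed.

**step 2** The neck.

By (4.1), the variation of $\mathcal F_2$ in the positions is $\int r^2B\,(\partial_Yf_1''-\partial_Y\varrho)$. Its field is therefore $Y^2+Y^3$, where

$$Y^2_{f_1}=r^{-2}\big(r^{2-\eta}\chi_0H\big)',\qquad Y^2_{f_2}=(\partial_s+2)^2B,$$

$$(Y^3_\xi,Y^3_{f_2})=-B\,\nabla_{(\phi,f_1)}\varrho .$$

Since $\mu\sin f_1\,\chi V\cdot\phi'=q'+\mu\sin f_1\,\chi V\cdot\psi$, we have

$$d\mathcal E_f[Y^2]=-\int w'Y^2_{f_1}+\int p\,(Y^2_{f_2})'+\mu\int\sin f_1\,\chi\,V\cdot\psi\;Y^2_{f_1}.\tag{4.8}$$

The last term is $O(\bar a\mathcal D)=O(\delta\mathcal D)$.

For $s\le0$ we have $Y^2_{f_1}=r^{-\eta}(H'+\frac74H)$. Insert $w'=H''+H'-6H$ and integrate by parts. This gives

$$-\int w'Y^2_{f_1}\ge\int_{s\le0}r^{-\eta}\big(\tfrac58H'^2+10H^2\big)-C\delta^2 .$$

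By (4.2) and Hardy's inequality, the integral on the right also controls $\int_{s\le0}r^{-\eta}w^2$.

Next, $(Y^2_{f_2})'=S(\partial_s)(r^{-\eta}\chi_0p)$, where

$$S(x)=\frac{x(x+2)^2}{(x+4)(x-1)}=x+1+\frac{16/5}{x+4}+\frac{9/5}{x-1}.$$

On the line $\operatorname{Re}x=-\frac\eta2=-\frac18$, the two fractions have real parts $\frac{128}{155}\alpha$ and $-\frac85\beta$, with $0<\beta\le\alpha\le1$. Hence, on that line,

$$\operatorname{Re}S\ge\tfrac78+\tfrac{128}{155}-\tfrac85>\tfrac1{10}.$$

Plancherel's theorem gives

$$\int\chi_0\,p\,(Y^2_{f_2})'\ge\frac1{10}\int r^{-\eta}\chi_0^2p^2 .$$

The part with $(1-\chi_0)p$ is $O(\delta^2)$. To see this, integrate by parts in the term coming from the summand $x$ of $S$; the other terms are bounded directly. Thus

$$d\mathcal E_f[Y^2]\ge c\,\mathcal D_f-C\delta\mathcal D-C\delta^2 .\tag{4.9}$$

**step 3** Coupling terms.

Three terms remain in $\frac d{dt}(\mathcal F_1+\mathcal F_2)$. All are supported in $I_2$, where $m=r^{-\eta}\simeq\lambda^{-\eta}$. Put $Z=\|z\|_{I_2}$. Then

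$$\lambda^{-\eta}Z^2\lesssim\mathcal D,\qquad\|\xi\|_{L^\infty(I_2)}\lesssim Z,\qquad\lambda^\eta\|B\|^2_{H^2(I_2)}\lesssim\mathcal D+\delta^2 .$$

First, (2.8) and (3.5) give

$$|d\mathcal E_f[Y^1]|\lesssim\lambda^{-\eta}\,\bar a\,(\bar a+\|w\|_{I_2})\,Z\lesssim\lambda^{-\eta/2}a^2\mathcal D^{1/2}+\delta\mathcal D .$$

Second, $\|Y^3\|_{H^1}\lesssim\mu\|B\|_{H^1(I_2)}$. So (3.6) gives $|d\mathcal E[Y^3]|\lesssim\mu(\mathcal D+\delta^2)$.

Third, we must vary $R_2$ along $Y^1+Y^2$. By (4.1) and (4.2), on $I_2$,

$$Y^2_{f_1}=mf_1'+m\big((1-\eta)H+6G-q\big),\qquad Y^2_{f_2}=mp+B'+8B .$$

The large bracket is $O(\delta)$ in $H^1(I_2)$. So every argument of $R_2$ varies by the same factor $m$ times its $s$ derivative, plus a remainder of the following size:

- $O(\lambda^{-\eta})$ in $L^\infty$ for $\phi$ and $f_1$, and in $L^2$ for $f_1'$;
- $O(\lambda^{-\eta}|\xi|)$ for $\xi$;
- $O(\lambda^{-\eta}Z+\|B\|_{H^2(I_2)})$ in $L^2$ for $\psi$, $\xi'$ and $p$.

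We integrate $m\,(R_2)'$ by parts, and use the structure of $R_2$ and $\|f_1'\|_2\le1$. This gives

$$\mu\Big|\int\partial_{Y^1+Y^2}R_2\Big|\lesssim\mu\big(\lambda^{-\eta}Z^2+Z\|B\|_{H^2(I_2)}\big)\lesssim\mu(\mathcal D+\delta^2).$$

Fix $\mu$ small, and add (4.7) and (4.9). We find constants $c,C_1>0$, independent of $N$, such that

$$\frac d{dt}(\mathcal F_1+\mathcal F_2)\ge c\,\mathcal D-C_1\lambda^{-\eta}a^4-C\delta^2 .\tag{4.10}$$

**step 4** The force on the bubble.

The field of $\mathcal P$ is $Y^4_\phi=-\chi_NV$, $Y^4_\xi=-\chi_N\phi_3\xi$. It dilates the bubble. Since $\chi_N=1$ on $I_2$, formula (2.8) gives

$$d\mathcal E_f[Y^4]=\int q'(q+w)=\frac{a^2}2+O\big(\delta\lambda^{\eta/2}\mathcal D^{1/2}\big).\tag{4.11}$$

By (2.7), $\partial_{Y^4}\psi=-\chi_N'V+\chi_N\phi_3\psi$. So the only other term which is linear in $z$ is $-\int\chi_N'\,V\cdot\psi$. It is supported in $N\le|\sigma|\le N+1$. There $|V|\lesssim e^{-N}+\delta$, and $\bar m\gtrsim\lambda^{-\eta}e^{-\eta N}$. Hence

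$$\Big|\int\chi_N'V\cdot\psi\Big|\le\big(Ce^{-N/2}+C_N\delta\big)\lambda^{\eta/2}\mathcal D^{1/2}.$$

All remaining terms of $d\mathcal E[Y^4]$ are bounded by $C_N\lambda^\eta\mathcal D$. By (3.7), the same holds for $\partial_t\mathcal P$.

Finally, (3.7) and the bound $|\mathcal P|\le C_N\lambda^{2+\eta/2}\mathcal D^{1/2}$ give

$$\big|\mathcal P\,\partial_t(a^2\lambda^{-\eta})\big|\le C_N\delta\mathcal D .$$

Multiply (4.11) by $a^2\lambda^{-\eta}$, and use Young's inequality and $|a|\lesssim\delta$. We obtain

$$\frac d{dt}\mathcal F_3\ge\frac14\lambda^{-\eta}a^4-\big(Ce^{-N}+C_N\delta\big)\mathcal D .\tag{4.12}$$

Add $8C_1$ times (4.12) to (4.10). Choose $N$ large, and then $\delta$ small. This proves (4.3). ∎

## 5. Finite time blow up

From now on, constants may depend on $g$ and $N$, but not on $d$ or $\delta_*$.

### 5.1. Proof of Theorem 1.1 (i)

Suppose that $u$ is global forward in time. We lift $f_1$ to a real valued function. After rescaling, we may assume that

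$$\lambda(0)^2\le\delta,\qquad|f_1(0,r)-f_1^\infty|\le d/8\quad\text{for }r\ge e^{-1}.$$

By (3.7) and (3.1), $\lambda(t)^2\lesssim\delta$ on $[0,1]$. So Proposition 4.1 applies on this interval, and

$$\int_0^1\big(\mathcal D+\lambda^{-\eta}a^4\big)\,dt\lesssim\delta^2 .\tag{5.1}$$

We now bound the integrand from below. By (2.6) and (3.6),

$$\Big|\frac d{dt}\int\varpi(s+1)f_1\Big|\lesssim\delta .$$

The oscillation of $f_1$ on $-1\le s\le0$ is also $O(\delta)$. Since $\delta\ll d$, it follows that $|f_1(t,r=1)-f_1^\infty|\le d/4$ for $t\in[0,1]$.

On the other hand, (3.1) shows that $f_1$ is within $O(\delta)$ of $2\pi\mathbb Z$ on $I_2$. Therefore, using (3.5),

$$\frac d2\le\int_{\log\lambda}^0|f_1'|\lesssim\int_{s\le0}|w|+\bar a\,|\log\lambda|\lesssim\mathcal D^{1/2}+\big(\lambda^{-\eta}a^4\big)^{1/4}.$$

The last inequality uses $|\log\lambda|\lesssim\lambda^{-\eta/4}$, and it holds however small $\lambda$ becomes. Hence $\mathcal D+\lambda^{-\eta}a^4\gtrsim d^4$ on $[0,1]$.

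Now (5.1) gives $d^4\lesssim\delta^2=\delta_*d^4$. This is false for small $\delta_*$, so $T<\infty$.

The map $\iota u(-t)$ also solves (1.1), and its datum satisfies (1.2). So $u$ blows up backward in time as well. ∎

### 5.2. Proof of Theorem 1.1 (iii)

Take $\tilde v=-v$ and $f_2=f_2^\infty$. Let $v$ be the harmonic map of scale one, cut off to $e_3$ at $r\sim R$. Let

$$f_1=f_1^\infty\big(1-\chi_0(\log r/\log R-1)\big).$$

As $R\to\infty$, the energy tends to $4\pi$. So (1.2) holds for large $R$.

The energy is continuous in $H^1$. For equivariant maps, $H^1$ convergence implies convergence of the horizontal components of $v$ and $\tilde v$ in $H^1(ds)$. Together with local uniform convergence in $r>0$, this gives uniform convergence of $v$ and $\tilde v$. Hence (1.2) is an open condition. ∎

## 6. Concentration of the bubble

We prove Theorem 1.1 (ii). In this section, norms are taken on $\mathbb R^2$.

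By (3.7), $\lambda^2$ is Lipschitz, with constant $O(\delta)$. It is enough to show that its limit at $T$ is zero. The bound on $\lambda$ then follows at once, and the bound on $v_3$ follows from (3.1) and (3.2). The statement on the energy follows by integrating (2.4) over $r<R$.

Assume instead that $\inf_{[0,T)}\lambda>0$. We adapt the continuation argument of [CSU] and [GKT].

**step 1** Gauge.

By (3.2), there is $r_1>0$ such that $u(t,x)$ lies in the region where $g=g_*$ for all $|x|\le2r_1$ and $t<T$. Choose a unitary frame at $u(t,0)$ adapted to the three factors, and transport it along rays.

Then $A_r=0$. The entries of the connection have the form $e^{ik\theta}$ times a radial function, with $|k|\le2$. The same holds for the components of $u_r$, $u_\theta$ and $u_t$. Moreover,

$$|A_\theta|\lesssim\int_0^r|\nabla u|^2\,\bar r\,d\bar r .$$

The Kähler identity $\mathrm{Rm}(X,JY)=\mathrm{Rm}(Y,JX)$ and equation (1.1) give

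$$\partial_rA_t=\mathrm{Rm}(u_r,u_t)=\tfrac12\partial_r\big[\mathrm{Rm}(u_r,Ju_r)\big]+O\big(|\nabla u|^2/r+|\nabla u|^3\big).$$

For $r\le2r_1$, the matrix $A_t$ is diagonal and radial. We choose the three phases of the frame at the origin so that $A_t$ has zero average over $[r_1,2r_1]$. Then

$$|A_t|\lesssim|\nabla u|^2+\int_r^\infty\Big(\frac{|\nabla u|^2}{\bar r}+|\nabla u|^3\Big)d\bar r+C(r_1)\big(1+\|\nabla u\|_3^3\big).$$

Each of $X=\partial_1u,\partial_2u,\partial_tu$ satisfies

$$\nabla_tX=J\big(\nabla_k\nabla_kX+\mathrm{Rm}(X,\partial_ku)\partial_ku\big).$$

Let $\Psi$ denote the components of $\nabla u$, or those of $u_t$. Use Hardy's inequalities, the bound $\|\int_r^\infty F\,d\bar r\|_2\lesssim\|F\|_1$, and $\|\nabla u\|_3^3\lesssim\|\nabla u\|_4^2$. We obtain

$$|i\partial_t\Psi+\Delta\Psi|\le(\mathcal V_1+\mathcal V_2)|\Psi|,\tag{6.1}$$

where

$$\|\mathcal V_1\|_2\lesssim\|\nabla u\|_4^2,\qquad\|\mathcal V_2\|_\infty\le C(r_1)\big(1+\|\nabla u\|_4^2\big).$$

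The constant in the bound for $\mathcal V_1$ depends only on $g$.

**step 2** Strichartz bounds.

Fix $N_1$ large, depending only on $g$. By (3.1), the derivatives $(u_r,u_\theta/r)$ equal $r^{-1}(V,K)$ up to $O(\delta)$ in $L^2$. By (3.2) and $|V|^2\le2\phi_3'+|\psi|^2$, we have $\int_{|\sigma|>N_1}|V|^2ds\lesssim e^{-2N_1}+\delta$.

Thus, at each time, the components of $\nabla u$ split into two parts. The first comes from $r^{-1}\chi_{N_1}(V,K)$, and it is bounded in $H^1\cap L^\infty$ uniformly in $t<T$. The second is $O(e^{-N_1}+\delta^{1/2})$ in $L^2$.

Let $I\subset[0,T)$ be a time interval with $|I|\le1$, and let $S_I=\|\nabla u\|_{L^4(I\times\mathbb R^2)}$. The Strichartz estimates and (6.1) give

$$S_I\lesssim e^{-N_1}+\delta^{1/2}+S_I^3+C'|I|^{1/4}(1+S_I^2),$$

where $C'$ may depend on $u$ but not on $I$. By continuity, $S_I$ is small on all intervals of a fixed small length.

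Hence $\nabla u\in L^4([0,T)\times\mathbb R^2)$. Applying (6.1)to $u_t$ on the same intervals gives $u_t\in L^\infty_tL^2_x\cap L^4_{t,x}$ up to time $T$.

**step 3** Higher regularity.

We have $\|\nabla^2u\|_2^2\lesssim\|u_t\|_2^2+\|\nabla u\|_4^4$. By step 2, $(|\nabla u|-C')_+$ is small in $L^2$ for a suitable constant $C'$. Ladyzhenskaya's inequality, applied to this function, lets us absorb the quartic term. So $\nabla u$ is bounded in $H^1$.

Elliptic regularity and Sobolev embedding then show that $\|\nabla^2u\|_4$ and $\|\nabla u\|_\infty$ belong to $L^4(0,T)$. The covariant energy estimate for $u_t$ reads

$$\frac d{dt}\|\nabla u_t\|_2\lesssim\|\nabla u\|_\infty^2\|\nabla u_t\|_2+\|\nabla u\|_\infty\|u_t\|_4\big(\|\nabla^2u\|_4+\|\nabla u\|_8^2+\|u_t\|_4\big).$$

By Gronwall's lemma, $\|\nabla\tau(u)\|_2=\|\nabla u_t\|_2$ is bounded on $[0,T)$. Hence so is $\|\nabla u\|_{H^2}$. This contradicts $T<\infty$, and the proof of Theorem 1.1 is complete. ∎
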